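# Convergence of an unfitted level set finite element method for two-phase Navier–Stokes flow with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence, with a rate, of a fully discrete method for the sharp-interface two-phase Navier–Stokes equations with surface tension, in two and three dimensions and for arbitrary positive densities and viscosities. The grid is fixed. The unknown interface is the zero set of a narrow-band level set function, which is transported by the computed velocity and reinitialised at every step. A time step consists of two linear solves. Under a step size condition, the velocity error in the energy norm and the interface error in $H^1$ are $O(\tau+h^k\tau^{-1/2})$ on any time interval on which the solution is smooth.

## 1. Introduction

Two fluids occupy regions $\Omega_\pm(t)$ of $\Omega=(0,1)^d$, $d\in\{2,3\}$. They are separated by an interface $\Gamma(t)=\partial\Omega_-(t)$ that moves with the fluid, and

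$$
\begin{aligned}
\rho_\pm\big(\partial_tu_\pm+(u_\pm\cdot\nabla)u_\pm-g\big)&=\operatorname{div}\mathbb T_\pm,& \operatorname{div}u_\pm&=0&&\text{in }\Omega_\pm(t),\\
[u]&=0,& [\mathbb T]\nu&=-\sigma H\nu&&\text{on }\Gamma(t).
\end{aligned}\tag{1}
$$

Here $\mathbb T_\pm=2\mu_\pm\mathbb Du_\pm-p_\pm I$, $\mathbb D$ is the symmetric gradient, and $[v]=v_--v_+$. The normal $\nu$ points into $\Omega_+$, and $H=\operatorname{div}_\Gamma\nu$. The constants $\rho_\pm,\mu_\pm,\sigma$ are positive. The boundary conditions are no-slip or periodic.

Problem (1) is a principal application of unfitted finite elements and level set transport [7, 8]. It motivates, for example, the analysis of Burman and Heimann [1], in which the velocity and the domain motion are prescribed. Energy-stable schemes for (1) are known [6]. The strongest error estimates we know for related problems with an unknown interface are the following.

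| Work | Problem | Discretisation |
|---|---|---|
| Li, Ma, Qiu [2] | (1) without surface tension | fitted moving mesh, semidiscrete |
| Bai, Garcke, Veerapaneni [3] | (1) without inertia | fitted moving mesh, $k\ge3$, $\tau\le Ch^k$ |
| Fernández, Li, Olshanskii [4] | fluid–structure interaction | CutFEM, interface tracked by the solid mesh, semidiscrete |
| Burman, Li [5] | scalar elliptic equation, normal velocity $\beta(u)$ | CutFEM with a level set, semidiscrete |

**What is new.** Theorem 1 treats the full system (1), with inertia, surface tension and jumps in both coefficients. To our knowledge it is the first convergence theorem for any sharp-interface discretisation of (1), fitted or unfitted.

The proof has three ingredients.

1. We measure the interface error by a relative entropy of the kind used by Fischer and Hensel [9] for weak–strong uniqueness. Its first variation cancels the capillary term in the momentum error equation.
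2. We combine transport and reinitialisation into an orthogonal projection in the $H^1$ norm of the advected surface. Up to consistency errors, this increases the entropy by a factor of only $1+C\tau$.
3. If $\mu_-\ne\mu_+$, the two exact velocities do not match on the computed interface. As in [9], we repair this with a solenoidal corrector. We smooth its data at scale $\sqrt h$. The Nitsche penalty tolerates the remaining mismatch, and a duality argument controls the time differences of the smoothed corrector.

The flow solver uses doubled unknowns with Nitsche coupling [10], the weak form of surface tension [11, 7], and Eulerian time stepping [12]. The ghost penalty [13] acts on all active faces, as in [1]. Least-squares fitting of distance functions is known in surface reconstruction [14], and a different $H^1$ reconstruction is used in [5].

## 2. The method and the theorem

We assume that $\Gamma(t)\subset\Omega$ is a smooth closed embedded hypersurface depending smoothly on $t\in[0,T]$. We also assume that $g$ is smooth and that $u_\pm,p_\pm$ are smooth up to the boundary of their space-time domains. Fix any smooth extensions of $u_\pm,p_\pm$ to $\overline\Omega\times[0,T]$.

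Let $s(\cdot,t)$ be the signed distance to $\Gamma(t)$, negative in $\Omega_-(t)$. Near $\Gamma(t)$ put $\nu=\nabla s$ and $H=\Delta s$. We write $\|\cdot\|_A$ for the $L^2(A)$ norm. Sobolev norms on a surface use tangential derivatives.

### Spaces

Divide $\Omega$ into closed cubes (cells) of side $h$, and let $t_n=n\tau$. Let

$$k\ge2\ \text{ if } d=2,\qquad k\ge4\ \text{ if } d=3 .$$

Velocities are continuous and piecewise $\mathbb Q_k$, and satisfy the boundary condition. Pressures are continuous and piecewise $\mathbb Q_{k-1}$. Level set functions are tensor-product splines of degree $k$ and maximal smoothness, so they are $C^1$. We write $I_h$ for Lagrange interpolation and $\Pi$ for a local $L^2$-stable spline quasi-interpolant.

For a set $A$, let $A^h$ be the union of the cells at distance less than $h$ from $A$. For a union $D$ of cells, define the ghost penalty

$$j_D(u,v)=\sum_{K,K'\subset D\text{ sharing a face}}\int_{K\cup K'}(u_K-u_{K'})\cdot(v_K-v_{K'}),\qquad j_D(v)=j_D(v,v),$$

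where $v_K$ is the polynomial that equals $v$ on $K$.

### Discrete geometry

Put $\Sigma^{-1}=\Gamma(0)$ and $\Omega^{-1}_\pm=\Omega_\pm(0)$. For $n\ge0$, the level set function $\phi^n$ is a spline on the band $B^n=(\Sigma^{n-1})^h$. It defines

$$\Sigma^n=\{\phi^n=0\},\qquad \Omega^n_\pm=(\Omega^{n-1}_\pm\setminus B^n)\cup\{\pm\phi^n>0\},\qquad D^n_\pm=(\Omega^n_\pm)^h .$$

Discrete velocities and pressures at level $n$ are pairs $v=(v_-,v_+)$ with $v_\pm$ defined on $D^n_\pm$. Let $\mathbf n$ be the normal of $\Sigma^n$ pointing into $\Omega^n_+$. Set

$$(u,v)_n=\sum_\pm\rho_\pm\int_{\Omega^n_\pm}u_\pm\cdot v_\pm,\qquad \|v\|_n^2=(v,v)_n,\qquad j_n(u,v)=\sum_\pm j_{D^n_\pm}(u_\pm,v_\pm),$$

$$
\begin{aligned}
a_n(u,v)&=\sum_\pm\int_{\Omega^n_\pm}2\mu_\pm\mathbb Du_\pm:\mathbb Dv_\pm+(h^{-2}+\tau^{-1})j_n(u,v)\\
&\quad+\int_{\Sigma^n}\Big(2\mu_+(\mathbb Dv_+)\mathbf n\cdot[u]-2\mu_+(\mathbb Du_+)\mathbf n\cdot[v]+h^{-1}[u]\cdot[v]\Big),\\
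b_n(q,v)&=-\sum_\pm\int_{\Omega^n_\pm}q_\pm\operatorname{div}v_\pm+\int_{\Sigma^n}q_+[v]\cdot\mathbf n .
\end{aligned}
$$

Where $\Sigma^n$ runs along a cell face, use either adjacent cell for gradients. Note that $b_n(1,v)=0$. All integrals are evaluated exactly.

### The scheme

Start from $\phi^0=\Pi s(\cdot,0)$ and $u^0_\pm=I_hu_\pm(0)$. Then alternate the following steps.

**Level set step.** Given level $n$, let $\tilde\Sigma=(\mathrm{id}+\tau u^n_-)(\Sigma^n)$. Let $N$ be the union of the cells meeting $\Sigma^n$, and let $\mathbf m=\nabla\phi^n/|\nabla\phi^n|$. Define $\phi^{n+1}$ as the spline on $B^{n+1}$ that minimises

$$\mathcal J(\psi)=\|\psi\|^2_{H^1(\tilde\Sigma)}+h^{-1}\|\mathbf m\cdot\nabla\psi-1\|_N^2+h^{-3}j_{B^{n+1}}(\psi).\tag{2}$$

The first term imposes the transport equation in characteristic form, $\phi^{n+1}(x+\tau u^n_-(x))=\phi^n(x)$ on $\Sigma^n$. The second is the linearised eikonal equation.

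**Flow step.** For $n\ge1$, given $\phi^n$ and $u^{n-1}$, find $(u^n,p^n)$ with $\sum_\pm\int_{\Omega^n_\pm}p^n_\pm=0$ such that, for all discrete $(v,q)$,

$$
\begin{aligned}
\Big(\frac{u^n-u^{n-1}}\tau+(u^{n-1}\cdot\nabla)u^{n-1}-g(t_n),v\Big)_n+a_n(u^n,v)+b_n(p^n,v)&=-\sigma\int_{\Sigma^n}\operatorname{div}_{\Sigma^n}v_-,\\
-b_n(q,u^n)+j_n(p^n,q)&=0 .
\end{aligned}\tag{3}
$$

Norms of pairs on $D^n$ are taken componentwise on $D^n_\pm$.

> **Theorem 1.** There are constants $c_0,C>0$, depending only on $k$, $T$, the data and the exact solution, with the following property. Suppose that
> $$\tau^2+h^{2k}/\tau\le c_0\,h^{d-1}\tau .\tag{4}$$
> Then the scheme is uniquely solvable for all $t_n\le T$. Each $\Sigma^n$ is the normal graph of a function $\eta^n$ over $\Gamma(t_n)$, and $D^n_\pm\supset\Omega_\pm(t_n)$. Moreover,
> $$
> \begin{aligned}
> &\max_n\Big(\|u^n-u(t_n)\|_{D^n}+\|\eta^n\|_{H^1(\Gamma(t_n))}+h^{-1/2}\|\phi^n-s(t_n)\|_{H^1(B^n)}\Big)\\
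> &\qquad+\Big(\tau\sum_n\|u^n-u(t_n)\|^2_{H^1(D^n)}\Big)^{1/2}\le C\Big(\tau+\frac{h^k}{\sqrt\tau}\Big),
> \end{aligned}
> $$
> $$\Big(\tau\sum_{n\ge1}\min_{c\in\mathbb R}\|p^n-p(t_n)-c\|^2_{D^n}\Big)^{1/2}\le C\Big(\sqrt\tau+\frac{h^k}\tau\Big).$$

For small $h$, condition (4) allows $\tau=h^{2k/3}$, which gives velocity and interface errors $O(h^{2k/3})$. It also allows $\tau=ch^{d-1}$ with $c$ small, which gives errors $O(\tau)$. In two dimensions the latter is the usual CFL scaling. The pressure bound tends to zero with $h$ under (4).

## 3. Preliminaries

Put

$$\varepsilon^2=\tau^2+h^{2k}/\tau,\qquad \kappa=h^{d-1}\tau ,$$

so that (4) reads $\varepsilon^2\le c_0\kappa$. For $c_0\le1$ it implies

$$\tau\le c_0h,\qquad h^k\le\tau,\qquad h^{2k-3(d-1)}\le c_0^3 .$$

Thus $h$ and $\tau/h$ are as small as we wish when $c_0$ is small. We use this without comment. Constants in $\lesssim$ and $\simeq$ are independent of $h$, $\tau$, $n$ and $c_0$.

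### 3.1 Graphs and the relative entropy

Let $\Gamma_0=\Gamma(0)$, with Laplace–Beltrami operator $\Delta_0$. Let $X_t:\Gamma_0\to\Gamma(t)$ be the flow of $u$. For a fixed small $\delta$,

$$\Lambda_t(y,s)=X_t(y)+s\,\nu(X_t(y),t),\qquad y\in\Gamma_0,\ |s|\le\delta,$$

are smooth coordinates near $\Gamma(t)$, and the second coordinate is the signed distance.

A *graph at time $t$* is a surface $\Sigma=\{\Lambda_t(y,\eta(y))\}$ with $\|\eta\|_{W^{1,\infty}}$ small. From now on heights are functions on $\Gamma_0$. We call $\eta$, or its graph, *admissible* if

$$\|\eta\|_{H^1}^2\lesssim\kappa\quad\text{and}\quad\|\eta\|^2_{W^{1,\infty}}\lesssim\tau .$$

Every admissible function satisfies

$$\|\eta\|_\infty\lesssim\sqrt{h\tau},\tag{5}$$

which is a small multiple of $h$. For $d=2$ this follows from $H^1\subset L^\infty$. For $d=3$ use $\|\eta\|^2_\infty\lesssim\|\eta\|^2_{W^{1,4}}\lesssim\|\eta\|_{H^1}\|\eta\|_{W^{1,\infty}}$.

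The relative entropy of a graph with normal $\mathbf n$ is

$$\mathcal E(\Sigma,t)=\int_\Sigma\big(1-\mathbf n\cdot\nu+\tfrac12s^2\big)=\tfrac12\int_\Sigma\big(|\mathbf n-\nu|^2+s^2\big).$$

Since $|\mathbf n-\nu|\simeq|\nabla\eta|$ and $|\nabla_\Sigma s|^2=1-(\mathbf n\cdot\nu)^2$, we have

$$\mathcal E\simeq\|\eta\|_{H^1}^2,\qquad \|s\|^2_{H^1(\Sigma)}\le2\mathcal E\le(1+C\|\nabla\eta\|_\infty^2)\|s\|^2_{H^1(\Sigma)}.\tag{6}$$

**Lemma 2.** Let $\Sigma$ be a $C^1$ graph at time $t$, and define

$$\mathcal E'[\zeta]=\int_\Sigma(\operatorname{div}_\Sigma\zeta-H\zeta\cdot\mathbf n)+\int_\Sigma\big(s\,\nu\cdot\zeta+\tfrac12s^2\operatorname{div}_\Sigma\zeta\big).\tag{7}$$

Then $|\mathcal E'[\zeta]|\lesssim\mathcal E^{1/2}\|\zeta\|_{H^1(\Sigma)}$. If $\|\zeta\|_{W^{1,\infty}(\Sigma)}$ is small, then

$$\mathcal E((\mathrm{id}+\zeta)\Sigma,t)\le\mathcal E(\Sigma,t)+\mathcal E'[\zeta]+C\|\zeta\|^2_{H^1(\Sigma)} .$$

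*Proof.* The left side equals

$$\int_\Sigma F\big(x+\zeta,\operatorname{cof}(I+\nabla_\Sigma\zeta)\mathbf n\big),\qquad F(x,\xi)=|\xi|\big(1+\tfrac12s(x)^2\big)-\xi\cdot\nu(x)\ge0 .$$

As a function of $(\zeta,\nabla_\Sigma\zeta)$, the integrand is nonnegative and bounded in $C^2$ on a fixed ball. Its gradient at $0$ is therefore bounded by a constant times the square root of its value at $0$. Taylor's formula and Cauchy–Schwarz give both estimates, with the first variation in place of $\mathcal E'$.

The variation of the area element is $\operatorname{div}_\Sigma\zeta$. By the divergence theorem, the variation of $\int_\Sigma\mathbf n\cdot\nu$ is $\int_\Sigma H\zeta\cdot\mathbf n$. So the first variation is (7) for smooth $\zeta$, and by density for all $\zeta\in H^1(\Sigma)$. ∎

### 3.2 Finite element tools

We use standard inverse estimates and the following facts.

*Approximation* (see, e.g., [15]). For $0\le i\le l\le k+1$ and $p\in\{2,\infty\}$,

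$$\|v-\Pi v\|_{W^{i,p}(K)}\lesssim h^{l-i}\|v\|_{W^{l,p}(K^*)},\qquad j_D(\Pi v)^{1/2}\lesssim h^l\|v\|_{H^l(D^*)},\tag{8}$$

where $^*$ denotes a $Ch$-neighbourhood. The second bound follows from the first by subtracting a polynomial on each pair of cells. Lagrange interpolants of smooth functions satisfy the corresponding bounds.

*Traces.* Let $\Sigma$ be a graph with sides $\Omega_\pm$. One-dimensional estimates along the normal lines give

$$\|v\|_\Sigma^2\lesssim\|v\|_{\Omega_\pm}\|v\|_{H^1(\Omega_\pm)},\qquad h\|v\|^2_\Sigma\lesssim\|v\|^2_{\Sigma^h}+h^2\|\nabla v\|^2_{\Sigma^h}.\tag{9}$$

For polynomials we have the inverse trace estimate $h\|v\|^2_{\Sigma\cap K}\lesssim\|v\|_K^2$, because $|\Sigma\cap K|\lesssim h^{d-1}$.

*Chains.* Suppose that a path of length at most $Lh$ in the open $h$-neighbourhood of $A$ joins two cells $K,K'$. Then they are joined by a chain of at most $C_L$ face-adjacent cells of $A^h$. Telescoping and equivalence of norms on polynomials give

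$$h^d|v_K-v_{K'}|^2+h^{d+2}|\nabla(v_K-v_{K'})|^2\le C_L\,j_{\rm chain}(v)\tag{10}$$

at all points within $Lh$ of $K$.

Define the energy norm

$$\|v\|_{1,n}^2=\|v\|^2_{H^1(D^n)}+h^{-1}\|[v]\|^2_{\Sigma^n}+(h^{-2}+\tau^{-1})j_n(v).$$

**Lemma 3.** Suppose that $\Sigma^n$ is an admissible graph with sides $\Omega^n_\pm$. For discrete velocities,

$$\|v\|^2_{D^n}\lesssim\|v\|_n^2+\tau\|v\|^2_{1,n},\qquad \|v\|^2_{1,n}\lesssim a_n(v,v)+\|v\|_n^2,\qquad |a_n(u,v)|\lesssim\|u\|_{1,n}\|v\|_{1,n}.\tag{11}$$

For discrete pressures of mean zero,

$$\|q\|_{D^n}\lesssim\sup_v\frac{b_n(q,v)}{\|v\|_{H^1(\Omega)}}+j_n(q)^{1/2}.\tag{12}$$

The supremum is over finite element velocities on all of $\Omega$, regarded as pairs $(v,v)$. These satisfy $\sqrt\tau\|v\|_{1,n}\lesssim\|v\|_{H^1(\Omega)}$.

*Proof.* Fix a sign, and write $O=\Omega^n_\pm$, $D=D^n_\pm$. Fix an integer $L\ge1$. For small $h$, each cell $K\subset D$ is joined to a block $Q_K\subset O$ of $L^d$ cells by a path as above of length $\lesssim Lh$. Each point lies in $\lesssim L^d$ of these blocks. For $L=1$, (10) gives

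$$\|v\|_D^2\lesssim\|v\|_O^2+j_D(v),\qquad\|\nabla v\|^2_D\lesssim\|\nabla v\|_O^2+h^{-2}j_D(v).\tag{13}$$

For general $L$, polynomials satisfy $h^2\|\nabla P\|_K^2\lesssim L^{-d-2}\|P\|^2_{Q_K}$. Hence (10) also gives

$$h\|\nabla v\|_D\le CL^{-1}\|v\|_O+C_L\,j_D(v)^{1/2}.\tag{14}$$

Korn's inequality $\|v\|_{H^1(O)}\lesssim\|\mathbb Dv\|_O+\|v\|_O$ holds uniformly, since $O$ is the image of $\Omega_\pm(t_n)$ under a map close to the identity in $W^{1,\infty}$. The flux terms cancel in $a_n(v,v)$. So (11) follows from (13) and the inverse trace estimate.

For (12), regard $q$ as a function on $\Omega$, with gradients taken in each phase. Choose $z\in H^1_0(\Omega)^d$ with $-\operatorname{div}z=q$ and $\|z\|_{H^1}\lesssim\|q\|_\Omega$. Its Scott–Zhang interpolant $v$ [16] satisfies $h^{-1}\|z-v\|_\Omega+\|v\|_{H^1}\lesssim\|z\|_{H^1}$. Integration by parts in each phase and (9) give

$$b_n(q,v)\ge\|q\|_\Omega^2-C\big(h\|\nabla q\|_\Omega+h^{1/2}\|[q]\|_{\Sigma^n}\big)\|q\|_\Omega .$$

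By (9) and (14), the bracket is at most $C(L^{-1/2}+h^{1/2})\|q\|_\Omega+C_Lj_n(q)^{1/2}$. Fix $L$ large and use (13) to obtain (12). The last assertion follows from $j_n(v)\lesssim h^2\|\nabla v\|_\Omega^2$. ∎

**Lemma 4.** Let $B=A^h$, where $A$ has Hausdorff distance at most $h/4$ from $\Gamma(t)$. Let $\phi$ be a spline on $B$, put $f=\phi-s(\cdot,t)$, and suppose that $G:=h^{-1}\|f\|^2_{H^1(B)}\lesssim\kappa$. Then

$$\|f\|_{W^{1,\infty}(B)}+h\|\nabla^2f\|_{L^\infty(B)}\lesssim\sqrt\tau .\tag{15}$$

The zero set of $\phi$ is an admissible $C^1$ graph with $\mathcal E\lesssim G+h^{2k}$. The function $\phi$ is negative on its inner side and positive on its outer side.

*Proof.* We have $\{|s|<3h/4\}\subset B\subset\{|s|\le3h\}$. Inverse estimates for $\phi-\Pi s$ give (15), because $h^{1-d}\kappa=\tau$. The inverse trace estimate gives $\|f\|^2_{H^1(\Sigma)}\lesssim G+h^{2k}$ on every graph $\Sigma\subset B$.

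In particular $f|_{\Gamma(t)}$ is admissible, so it is $O(\sqrt{h\tau})$ by (5). Every point of $B$ is joined to $\Gamma(t)$ by a path in $B$ of length $\lesssim h$. Hence $|f|\lesssim\sqrt{h\tau}$ on $B$, and $\phi$ has the sign of $s$ where $|s|\ge h/2$.

Since $\partial_\nu\phi=1+O(\sqrt\tau)$, each normal segment $|s|\le h/2$ contains exactly one zero. The implicit function theorem gives $|\nabla\eta|\lesssim\sqrt\tau$. Finally, $s=-f$ on the zero set, so (6) gives the bound on $\mathcal E$. ∎

### 3.3 The corrector

The smooth field $[u]$ vanishes on $\Gamma(t)$, so $[u]=s\,\mathbf a$ nearby with $\mathbf a$ smooth. On $\Gamma(t)$ we have $\mathbf a\cdot\nu=\operatorname{div}[u]=0$.

Let $\chi\in C_c^\infty(-\delta,\delta)$ equal $1$ near $0$. For a function $\theta$ on $\Gamma_0$, define

$$\Theta(y,s)=\chi(s)\,s\,(e^{s^2\Delta_0}\theta)(y),\qquad (\mathcal L_t\theta)_i=\sum_j\partial_j\big((\Theta\circ\Lambda_t^{-1})(\mathbf a_i\nu_j-\nu_i\mathbf a_j)\big).$$

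By antisymmetry, $\operatorname{div}\mathcal L_t\theta=0$. On $\Gamma(t)$ we have $\Theta=0$ and $\nabla(\Theta\circ\Lambda_t^{-1})=\theta\nu$, so $\mathcal L_t\theta=\theta\mathbf a$ there.

For $\lambda\ge0$ and $|s|\le\delta$ we have $|\partial_s^i(se^{-s^2\lambda^2})|\lesssim(1+\lambda)^{i-1}$. Expansion in eigenfunctions of $\Delta_0$ therefore gives

$$\sup_s\|\partial_s^i\Theta(\cdot,s)\|_{H^l}\lesssim\|\theta\|_{H^{i+l-1}} .$$

Consequently, for $l\ge0$,

$$\|\mathcal L_t\theta\|_{H^l(\Omega)}\lesssim\|\theta\|_{H^l},\qquad \|\partial_t\mathcal L_t\theta\|_\Omega+\sup_s\|\partial_s((\mathcal L_t\theta)\circ\Lambda_t)\|_{\Gamma_0}\lesssim\|\theta\|_{H^1}.\tag{16}$$

**Lemma 5.** Let $\Sigma$ be an admissible graph at time $t$ with height $\eta$, and let $w=\mathcal L_te^{h\Delta_0}\eta$. Then

$$\|w\|_{H^1(\Omega)}+h^{-1/2}\|[u]-w\|_\Sigma\lesssim\mathcal E^{1/2},$$

$$h^k\|w\|_{H^{k+1}(\Omega)}+h^{-1/2}\|([u]-w)\cdot\mathbf n\|_\Sigma\lesssim\sqrt\tau\,\mathcal E^{1/2}.$$

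*Proof.* The function $\theta=e^{h\Delta_0}\eta$ satisfies

$$\|\theta\|_{H^1}+h^{k/2}\|\theta\|_{H^{k+1}}+h^{-1/2}\|\eta-\theta\|_{\Gamma_0}\lesssim\|\eta\|_{H^1}.$$

Together with (16) and $h^k\le\tau$, this gives the two volume bounds.

Put $\mathbf a_0(y)=\mathbf a(\Lambda_t(y,0))$. At the point $\Lambda_t(y,\eta(y))$,

$$[u]-w=(\eta-\theta)\mathbf a_0+O(\eta^2)-\int_0^{\eta(y)}\partial_s(w\circ\Lambda_t)\,ds .$$

By Minkowski's inequality, (16) and (5), the last two terms have $L^2$ norm $\lesssim\|\eta\|_\infty\|\eta\|_{H^1}\lesssim\sqrt{h\tau}\,\mathcal E^{1/2}$. The first term has norm $\lesssim\sqrt h\,\mathcal E^{1/2}$. Its normal component gains a factor $\sqrt\tau$, since $|\mathbf a_0\cdot\mathbf n|=|\mathbf a_0\cdot(\mathbf n-\nu)|\lesssim\sqrt\tau$. ∎

## 4. The induction hypothesis

Let $\eta^n$, $\mathcal E_n$, $\mathcal E_n'$ and $w^n$ be the height, entropy, first variation and corrector of $\Sigma^n$ at time $t_n$. Define

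$$\hat u^n=\big(I_hu_-(t_n),\ I_hu_+(t_n)+\Pi w^n\big),\qquad e^n=u^n-\hat u^n .$$

Let $q^n$ be $p^n-I_hp(t_n)$ minus its mean. Let $R_{n+1}^2=\mathcal J(\phi^{n+1})$ be the minimum of (2). Set $q^0=0$ and $R_0=0$. The error quantities are

$$G_n=h^{-1}\|\phi^n-s(t_n)\|^2_{H^1(B^n)},\qquad A_n=\|e^n\|_n^2+\mathcal E_n+G_n,\qquad \mathcal D_n=\tau\|e^n\|^2_{1,n}+\tau^2\|q^n\|^2_{D^n},$$

$$M_n=\max_{m\le n}A_m+\sum_{m\le n}(\mathcal D_m+R_m^2).$$

**Hypothesis $(\mathrm I_n)$.** The scheme is uniquely solvable up to level $n$, and $M_n\le\kappa$. For $m\le n$, the surface $\Sigma^m$ is a graph with sides $\Omega^m_\pm$, and $\Sigma^{m-1}$ has Hausdorff distance at most $h/4$ from $\Gamma(t_m)$.

Under $(\mathrm I_n)$, Lemma 4 shows that $\Sigma^n$ is admissible. The constants come from the bound $G_n\le\kappa$ alone, so they do not grow with $n$.

By (11) and inverse estimates, $(\mathrm I_n)$ also gives

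$$\|e^n\|_{L^\infty(D^n)}\lesssim\sqrt{\tau/h},\qquad\|\nabla e^n\|_{L^\infty(D^n)}\lesssim h^{-1/2},\qquad \|u^n\|_{L^\infty(D^n)}+\|u^n_-\|_{H^1(\Sigma^n)}\lesssim1.\tag{17}$$

Here we used $\|e^n\|^2_{1,n}\le h^{d-1}$ and $\|\Pi w^n\|_\infty\lesssim h^{-d/2}\kappa^{1/2}$.

Whenever $\Sigma^n$ is admissible, the inverse trace estimate and Lemma 2 give

$$\tau^2\|e^n_-\|^2_{H^1(\Sigma^n)}\lesssim\frac\tau h\mathcal D_n,\qquad \tau|\mathcal E'_n[e^n_-]|\le\tfrac12\mathcal E_n+C\frac\tau h\mathcal D_n .\tag{18}$$

Initially $G_0+\mathcal E_0\lesssim h^{2k}$ and $e^0=(0,-\Pi w^0)$. Lemma 5 and (8) give $M_0\lesssim h^{2k}\le\varepsilon^2$. So $(\mathrm I_0)$ holds for small $c_0$.

## 5. The interface update

Throughout this section we assume $(\mathrm I_n)$ and $t_{n+1}\le T$.

**Lemma 6 (advection).** The surface $\tilde\Sigma$ is an admissible graph at time $t_{n+1}$. Its height $\tilde\eta$ and entropy $\tilde{\mathcal E}$ satisfy

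$$\|\tilde\eta-\eta^n\|_\infty\lesssim\tau,\qquad\|\tilde\eta-\eta^n\|_{\Gamma_0}\lesssim\tau\big(\|e^n\|_{1,n}+\mathcal E_n^{1/2}+\tau\big),\tag{19}$$

$$\tilde{\mathcal E}\le\mathcal E_n+\tau\mathcal E_n'[e^n_-]+C\frac\tau h\mathcal D_n+C\tau(\mathcal E_n+\tau^2).\tag{20}$$

*Proof.* The map $Y=\Lambda_{t_{n+1}}\circ\Lambda_{t_n}^{-1}$ preserves the signed distance, and $\nabla Y=I+O(\tau)$. It transforms both $\nu$ and the normal of any surface by the map $\xi\mapsto\nabla Y^{-T}\xi/|\nabla Y^{-T}\xi|$, which is $(1+C\tau)$-Lipschitz on the unit sphere. Hence, for every graph $\Sigma'$,

$$\mathcal E(Y\Sigma',t_{n+1})\le(1+C\tau)\,\mathcal E(\Sigma',t_n).\tag{21}$$

Write $Y^{-1}=\mathrm{id}-\tau W+\tau^2W_2$, where $W=\partial_t\Lambda_t\circ\Lambda_t^{-1}$ at $t=t_n$ and $W_2$ is bounded in $C^1$. Then $Y^{-1}\tilde\Sigma=(\mathrm{id}+\zeta)\Sigma^n$, where $\zeta=\tau e^n_-+\zeta'$ and, with $\tilde x=x+\tau u^n_-(x)$,

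$$\zeta'=\tau(I_hu_--u_-)+\tau(u_--W)+\tau\big(W(x)-W(\tilde x)\big)+\tau^2W_2(\tilde x).$$

Since $W=u_-$ on $\Gamma(t_n)$, the difference $u_--W$ is $s$ times a smooth field. By (6), (17) and $h^k\le\tau$,

$$\|\zeta'\|_{H^1(\Sigma^n)}\lesssim\tau(\mathcal E_n^{1/2}+\tau),\qquad|\zeta|\lesssim\tau(|e^n_-|+|\eta^n|+\tau),\qquad\|\zeta\|_{W^{1,\infty}}\lesssim\tau h^{-1/2}\le\sqrt\tau .$$

In the coordinates $\Lambda_{t_n}$, the map $\mathrm{id}+\zeta$ sends $(y,\eta^n(y))$ to a point $(y',s')$ at distance $\lesssim|\zeta|$. The map $y\mapsto y'$ is a small Lipschitz perturbation of the identity, hence a bi-Lipschitz bijection of $\Gamma_0$. So $\tilde\eta(y')=s'$ defines a height function with $\|\tilde\eta\|_{W^{1,\infty}}\lesssim\sqrt\tau$ and $|\tilde\eta(y)-\eta^n(y)|\lesssim|\zeta|$. This proves (19).

Lemma 2, (18) and (21) give (20). In particular $\tilde{\mathcal E}\lesssim\mathcal E_n+\mathcal D_n+\tau^3\lesssim\kappa$, so $\tilde\Sigma$ is admissible. ∎

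**Lemma 7 (reinitialisation).** The functional (2) has a unique minimiser, and $\Sigma^{n+1}$ is an admissible graph with sides $\Omega^{n+1}_\pm$. With $R=R_{n+1}$ and $\omega=\eta^{n+1}-\tilde\eta$,

$$G_{n+1}\lesssim\tilde{\mathcal E}+\tau(G_n+\varepsilon^2),\tag{22}$$

$$\|\omega\|_{\Gamma_0}\lesssim hR,\qquad\|e^{h\Delta_0}\omega\|_{\Gamma_0}\lesssim\sqrt\tau R,\tag{23}$$

$$\mathcal E_{n+1}+\tfrac18R^2\le\tilde{\mathcal E}+C\tau(\tilde{\mathcal E}+G_n+\varepsilon^2).\tag{24}$$

*Proof.* In this proof $s,\nu,\Gamma,\Lambda$ refer to time $t_{n+1}$, and $B=B^{n+1}$. By (5), $\Sigma^n$ has Hausdorff distance at most $h/4$ from $\Gamma$. We have $N\subset B^n\cap B$ and $|B|\lesssim h$. On $N$,

$$|\mathbf m-\nu|\lesssim|\nabla(\phi^n-s(t_n))|+\tau\lesssim\sqrt\tau .$$

Consequently,

$$h^{-1}\int_N|\mathbf m-\nu|^2\lesssim\kappa,\qquad h^{-1}\int_N|\mathbf m-\nu|^4\lesssim\tau G_n+\tau^4\lesssim\tau\kappa .\tag{25}$$

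Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_\sim$ be the inner product and norm of $H^1(\tilde\Sigma)$. Put

$$S(\psi)^2=h^{-1}\|\mathbf m\cdot\nabla\psi\|^2_N+h^{-3}j_B(\psi).$$

*Step 1: coercivity.* We claim that every spline on $B$ satisfies

$$h^{-1}\|\psi\|^2_{H^1(B)}\lesssim\|\psi\|_\sim^2+S(\psi)^2.\tag{26}$$

Given a cell $K\subset B$, choose a cell $K'\subset N$ and a point $x_0\in\tilde\Sigma$ within $Ch$ of $K$. Let $\nu_0=\nu(x_0)$, and let $O$ be the flat disc of radius $h/8$ about $x_0$ orthogonal to $\nu_0$. A piece $\tilde O\subset B$ of $\tilde\Sigma$ is a graph over $O$ with slope $\lesssim h+\sqrt\tau$. Also $|\mathbf m-\nu_0|\lesssim h+\sqrt\tau$ on $K'$.

A polynomial $P$ with $\nu_0\cdot\nabla P=0$ on $K'$ and $\nabla_OP=0$ on $O$ is constant. Scaling, and compactness in $\nu_0$ and in the relative position of $K'$, give

$$h^{d-1}\|\nabla P\|^2_{L^\infty(\{|x-x_0|\le Ch\})}\lesssim\|\nabla_OP\|^2_O+h^{-1}\|\nu_0\cdot\nabla P\|^2_{K'} .$$

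Replacing $(O,\nu_0)$ by $(\tilde O,\mathbf m)$ changes the right side by at most $C(h+\sqrt\tau)$ times the left side. So the inequality survives this replacement. Adding $\|P\|^2_{\tilde O}$ on the right also controls $h^{d-1}\|P\|_\infty^2$ on the same ball.

Take $P=\psi_K$. On $\tilde O$ and $K'$, replace $P$ by $\psi$ using (10), with paths that run to $\Sigma^n$ and then along it. This costs $Ch^{-3}$ times nearby terms of $j_B(\psi)$. Summing over $K$ proves (26). Hence there is a unique minimiser $\phi=\phi^{n+1}$.

*Step 2: orthogonality.* Put $s_h=\Pi s$ and $f=\phi-s$. Since $\mathcal J$ is quadratic,

$$\mathcal J(s_h)=R^2+\|\phi-s_h\|_\sim^2+S(\phi-s_h)^2 .$$

The identity $\mathbf m\cdot\nabla s-1=-\frac12|\mathbf m-\nu|^2$, together with (8) and (25), gives

$$\mathcal J(s_h)\le\|s_h\|^2_\sim+C(h^{2k}+\tau G_n+\tau^4).$$

By (6) and $\|\phi\|_\sim\le R$, we also have

$$\|s_h\|_\sim^2-\|\phi-s_h\|_\sim^2=\|s\|_\sim^2-\|f\|_\sim^2+2\langle s_h-s,\phi\rangle\le2\tilde{\mathcal E}-\|f\|_\sim^2+Ch^kR .$$

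Combining these and using $h^{2k}+\tau^4\le\tau\varepsilon^2$ yields

$$\|f\|_\sim^2+\tfrac12R^2+S(\phi-s_h)^2\le2\tilde{\mathcal E}+C\tau(G_n+\varepsilon^2).\tag{27}$$

Now (26) gives (22), so $G_{n+1}\lesssim\kappa$. By Lemma 4, $\Sigma^{n+1}$ is an admissible graph and $f$ satisfies (15). Points outside $B$ are at distance at least $h$ from $\Sigma^n$, so their old phase labels agree with the sign of $s$. Hence $\Omega^{n+1}_\pm$ are the two sides of $\Sigma^{n+1}$.

*Step 3: duality.* Let $r(y)=\phi(\Lambda(y,\tilde\eta(y)))$, so that $\|r\|_{H^1}\lesssim R$. Let $0\le l\le k-1$ and $\gamma\in H^l(\Gamma_0)$. Define $\xi\in H^1(\Gamma)$ by

$$(\xi,v)_{H^1(\Gamma)}=\int_{\Gamma_0}\gamma\,(v\circ X_{t_{n+1}})\qquad\text{for all }v\in H^1(\Gamma).$$

Elliptic regularity gives $\|\xi\|_{H^{l+2}(\Gamma)}\lesssim\|\gamma\|_{H^l}$. Extend $\xi$ constantly along normals.

The metric of $\tilde\Sigma$, pulled back to $\Gamma$, differs from that of $\Gamma$ by $O(|\tilde\eta|+|\nabla\tilde\eta|^2)=O(\sqrt{h\tau})$. Thus

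$$\Big|\int_{\Gamma_0}r\gamma-\langle\phi,\xi\rangle\Big|\lesssim\sqrt{h\tau}\,R\,\|\gamma\|_{\Gamma_0}.$$

The Euler–Lagrange equation of (2) gives $|\langle\phi,\Pi\xi\rangle|\le R\,S(\Pi\xi)$. On a strip of width $Ch$ about $\Gamma$, the $H^{l+2}$ norm of $\xi$ is $\lesssim h^{1/2}\|\gamma\|_{H^l}$. By (8), (9) and $\nu\cdot\nabla\xi=0$,

$$\|\xi-\Pi\xi\|_\sim+S(\Pi\xi)\lesssim h^{l+1}\|\gamma\|_{H^l}+h^{-1/2}\|(\mathbf m-\nu)\cdot\nabla\xi\|_N .$$

We estimate the last term with (25). For $d=2$ it is $\lesssim\kappa^{1/2}\|\nabla\xi\|_{L^\infty(\Gamma)}$. For $d=3$ it is $\lesssim(\tau\kappa)^{1/4}\|\nabla\xi\|_{L^4(\Gamma)}$. In both cases it is $\lesssim\sqrt{h\tau}\|\xi\|_{H^2(\Gamma)}$. We conclude that

$$\Big|\int_{\Gamma_0}r\gamma\Big|\lesssim R\big(\sqrt{h\tau}\,\|\gamma\|_{\Gamma_0}+h^{l+1}\|\gamma\|_{H^l}\big).$$

First take $l=0$. Then take $l=k-1$ and $\gamma=e^{h\Delta_0}\gamma'$, for which $h^k\|\gamma\|_{H^{k-1}}\lesssim h^{(k+1)/2}\|\gamma'\|_{\Gamma_0}\le\sqrt\tau\|\gamma'\|_{\Gamma_0}$. This gives

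$$\|r\|_{\Gamma_0}\lesssim hR,\qquad\|e^{h\Delta_0}r\|_{\Gamma_0}\lesssim\sqrt\tau R.\tag{28}$$

*Step 4: passing to the new surface.* Let $\hat f=f\circ\Lambda$. Then $\eta^{n+1}+\hat f(y,\eta^{n+1})=0$ and $\tilde\eta+\hat f(y,\tilde\eta)=r$. Subtracting,

$$\omega+r=\hat f(y,\tilde\eta)-\hat f(y,\eta^{n+1}).$$

Since $f$ is $C^1$ and satisfies (15),

$$|\omega+r|\lesssim\sqrt\tau|\omega|,\qquad|\nabla(\omega+r)|\lesssim\sqrt\tau\big(h^{-1}|\omega|+|\nabla\omega|\big).$$

With (28), this proves (23) and $\|\nabla\omega\|_{\Gamma_0}\lesssim R$.

For a graph $\Sigma$ with height $\eta$, the norm $\|f\|_{H^1(\Sigma)}$ is the $L^2(\Gamma_0)$ norm of the vector $J^{1/2}(f,P\nabla f)$ evaluated at $\Lambda(y,\eta(y))$. The area element $J$ and the tangential projection $P$ are smooth functions of $(y,\eta,\nabla\eta)$. By (15), changing $\tilde\eta$ to $\eta^{n+1}$ changes this vector by $\lesssim\sqrt\tau(h^{-1}|\omega|+|\nabla\omega|)$. Therefore

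$$\|f\|_{H^1(\Sigma^{n+1})}\le\|f\|_\sim+C\sqrt\tau R .$$

On $\Sigma^{n+1}$ we have $s=-f$. By (6) and Young's inequality,

$$2\mathcal E_{n+1}\le(1+C\tau)\big(\|f\|_\sim+C\sqrt\tau R\big)^2\le(1+C'\tau)\|f\|^2_\sim+\tfrac14R^2 .$$

Together with (27), this is (24). ∎

**Lemma 8 (change of level).** We have $\Omega^{n+1}_\pm\subset D^n_\pm$, and

$$\|e^n\|^2_{n+1}\le\|e^n\|_n^2+C\tau\|e^n\|_n\|e^n\|_{1,n}+C\sqrt h\,(\mathcal D_n+R^2_{n+1}),\tag{29}$$

$$\|w^{n+1}-w^n\|_\Omega\lesssim\tau\big(\|e^n\|_{1,n}+\mathcal E_n^{1/2}+\tau\big)+\sqrt\tau R_{n+1}.\tag{30}$$

*Proof.* Suppose that $x=\Lambda_{t_n}(y,s)=\Lambda_{t_{n+1}}(y',s')$ changes phase. The two coordinate pairs differ by $O(\tau)$, and $s-\eta^n(y)$ and $s'-\eta^{n+1}(y')$ have opposite signs. By (19),

$$|s-\eta^n(y)|\lesssim\tau+|\omega(y)|.$$

By (5) this is less than $h/2$, which proves the inclusion.

Let $e^*(y)$ be the maximum of $|e^n_\pm(\Lambda_{t_n}(y,s))|$ over both signs and over $|s-\eta^n(y)|\le h/2$. The one-dimensional Sobolev inequality on the normal lines in $D^n_\pm$, and (11), give

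$$\|e^*\|^2_{\Gamma_0}\lesssim\|e^n\|_{D^n}\|e^n\|_{1,n}\lesssim\big(\|e^n\|_n+\sqrt\tau\|e^n\|_{1,n}\big)\|e^n\|_{1,n}.$$

Now $\|e^n\|^2_{n+1}-\|e^n\|^2_n\lesssim\int_{\Gamma_0}(\tau+|\omega|)(e^*)^2$. By (17) and (23),

$$\int_{\Gamma_0}|\omega|(e^*)^2\lesssim hR_{n+1}\sqrt{\tau/h}\,\|e^n\|_{1,n}\le\sqrt h\,R_{n+1}\mathcal D_n^{1/2}.$$

This proves (29).

By (16),

$$\|w^{n+1}-w^n\|_\Omega\lesssim\tau\|\eta^n\|_{H^1}+\|\tilde\eta-\eta^n\|_{\Gamma_0}+\|e^{h\Delta_0}\omega\|_{\Gamma_0}.$$

So (30) follows from (19) and (23). ∎

## 6. The flow step

**Lemma 9.** Assume $(\mathrm I_{n-1})$ and $t_n\le T$. Then (3) has a unique solution. There is a constant $c_1>0$ such that, for all $\lambda\in(0,1]$,

$$
\begin{aligned}
\tfrac12\|e^n\|_n^2+c_1\mathcal D_n+\sigma\tau\mathcal E_n'[e^n_-]\le{}&\tfrac12\|e^{n-1}\|^2_{n-1}+C(\lambda+\sqrt h)(\mathcal D_{n-1}+R_n^2)\\
&+C\lambda^{-1}\tau(A_n+A_{n-1}+\varepsilon^2).
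\end{aligned}\tag{31}
$$

*Proof.* By Lemmas 7 and 8, $\Sigma=\Sigma^n$ is admissible and $u^{n-1}_\pm$ is defined on $\Omega^n_\pm$. Testing the homogeneous version of (3) with its solution gives $u=0$ and $j_n(p)=0$, by (11). Then $p=0$ by (12). So the square system (3) is uniquely solvable.

Put

$$\alpha=\|e^{n-1}\|_{1,n-1}+\mathcal E_{n-1}^{1/2}+\tau^{-1/2}R_n+\tau,\qquad\beta=\mathcal E_n^{1/2}+\varepsilon .$$

We claim that

$$
\begin{aligned}
\tau^{-1}(e^n-e^{n-1},v)_n+a_n(e^n,v)+b_n(q^n,v)+\sigma\mathcal E'_n[v_-]&=F_1(v),\\
-b_n(q,e^n)+j_n(q^n,q)&=F_2(q),
\end{aligned}\tag{32}
$$

where

$$|F_1(v)|\lesssim\alpha\|v\|_n+\beta\|v\|_{1,n},\qquad|F_2(q)|\lesssim\sqrt\tau\,\beta\,\|q\|_{D^n}.\tag{33}$$

Exact quantities below are evaluated at $t_n$.

*The exact solution on the computed phases.* The residuals of the two bulk equations in (1) are smooth and vanish on $\Omega_\pm(t_n)$. They are therefore $O(s^2)$, and their $L^2(\Omega^n_\pm)$ norms are

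$$\lesssim\|\eta^n\|_\infty\|\eta^n\|_{\Gamma_0}\lesssim\sqrt\tau\,\mathcal E_n^{1/2}.\tag{34}$$

On $\Sigma$, the stress condition gives $|[\mathbb T]\mathbf n+\sigma H\mathbf n|\lesssim|s|+|\mathbf n-\nu|$. Integrate by parts in each computed phase, and use

$$\mathbb T_-\mathbf n\cdot v_--\mathbb T_+\mathbf n\cdot v_+=[\mathbb T]\mathbf n\cdot v_-+\mathbb T_+\mathbf n\cdot[v].$$

This gives

$$(\partial_tu+(u\cdot\nabla)u-g,v)_n+\ell(v)+\sigma\int_\Sigma H\mathbf n\cdot v_-=O\big(\mathcal E_n^{1/2}\|v\|_{1,n}\big),\tag{35}$$

where

$$\ell(v)=\sum_\pm\int_{\Omega^n_\pm}\mathbb T_\pm:\nabla v_\pm-\int_\Sigma\mathbb T_+\mathbf n\cdot[v].$$

Subtract (35) from the first equation in (3). There are four contributions to $F_1$ besides the right side of (35).

*Surface tension.* The difference is $\sigma$ times the first integral in (7), with $\zeta=v_-$. The second integral in (7) is

$$\lesssim\mathcal E_n^{1/2}\big(\|v_-\|_\Sigma+\|\eta^n\|_\infty\|\nabla v_-\|_\Sigma\big)\lesssim\mathcal E_n^{1/2}\|v\|_{1,n}.$$

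*Time difference.* By (30) and the $L^2$ stability of $\Pi$,

$$\|\tau^{-1}(\hat u^n-\hat u^{n-1})-\partial_tu\|_n\lesssim\alpha .$$

*Convection.* By (17) and Lemma 5,

$$\|(u^{n-1}\cdot\nabla)u^{n-1}-(u\cdot\nabla)u\|_n\lesssim\|u^{n-1}-u\|_{H^1(D^{n-1})}\lesssim\alpha .$$

*Viscous and pressure terms.* By (8), (9) and Lemma 5,

$$\|\Pi w^n\|_{H^1}+h^{-1/2}\|[\hat u^n]\|_\Sigma+(h^{-1}+\tau^{-1/2})j_n(\hat u^n)^{1/2}\lesssim\beta .$$

Also $\|I_hu-u\|_{W^{1,\infty}}+\|I_hp-p\|_\infty\lesssim h^k$. With the inverse trace estimate, these give

$$|a_n(\hat u^n,v)+b_n(I_hp,v)-\ell(v)|\lesssim\beta\|v\|_{1,n}.$$

This proves the bound on $F_1$.

*The constraint.* We have $F_2(q)=b_n(q,\hat u^n)-j_n(I_hp,q)$. Using $\operatorname{div}w^n=0$, (34), (8), (9) and the second estimate of Lemma 5, we find

$$\sum_\pm\|\operatorname{div}\hat u^n_\pm\|_{\Omega^n_\pm}+h^{-1/2}\|[\hat u^n]\cdot\mathbf n\|_\Sigma+j_n(I_hp)^{1/2}\lesssim h^k+\sqrt\tau\,\mathcal E_n^{1/2}\le\sqrt\tau\,\beta .$$

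Since $h\|q_+\|^2_\Sigma+j_n(q)\lesssim\|q\|^2_{D^n}$, this proves (33).

*Pressure.* Let

$$Q=\|e^n-e^{n-1}\|_n^2+\tau\|e^n\|^2_{1,n}+\tau j_n(q^n).$$

Insert the first equation of (32) into (12). For the test functions in (12) we have $\sqrt\tau\|v\|_{1,n}\lesssim\|v\|_{H^1}$, and Lemma 2 gives $|\mathcal E_n'[v]|\lesssim h^{-1/2}\mathcal E_n^{1/2}\|v\|_{H^1}$. Since $\tau\le h$, we obtain

$$\tau^2\|q^n\|^2_{D^n}\lesssim Q+\tau^2\alpha^2+\tau\beta^2,\qquad\text{hence}\qquad\mathcal D_n\lesssim Q+\tau^2\alpha^2+\tau\beta^2.\tag{36}$$

*Energy.* Test (32) with $(\tau e^n,\tau q^n)$. By (11) and (33),

$$\tfrac12\|e^n\|^2_n-\tfrac12\|e^{n-1}\|^2_n+cQ+\sigma\tau\mathcal E_n'[e^n_-]\lesssim\tau\|e^n\|_n^2+\tau\alpha\|e^n\|_n+\sqrt\tau\,\beta\,\mathcal D_n^{1/2}.$$

Use (36) to replace $Q$ by $\mathcal D_n$, and absorb the last term by Young's inequality. Next, $\tau\alpha\|e^n\|_n\le\lambda\tau\alpha^2+\lambda^{-1}\tau A_n$, and

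$$\tau\alpha^2\lesssim\mathcal D_{n-1}+R_n^2+\tau(A_{n-1}+\varepsilon^2).$$

Finally, (29) replaces $\|e^{n-1}\|_n^2$ by $\|e^{n-1}\|^2_{n-1}$ at a cost of

$$C(\lambda+\sqrt h)(\mathcal D_{n-1}+R_n^2)+C\lambda^{-1}\tau A_{n-1}.$$

This gives (31). ∎

## 7. Proof of Theorem 1

Assume $(\mathrm I_{n-1})$ and $t_n\le T$. Sections 5 and 6 establish every part of $(\mathrm I_n)$ except the bound $M_n\le\kappa$.

For $1\le m\le n$, the estimates (20) and (24) give

$$\mathcal E_m+\tfrac18R_m^2\le\mathcal E_{m-1}+\tau\mathcal E'_{m-1}[e^{m-1}_-]+C\frac\tau h\mathcal D_{m-1}+C\tau(A_{m-1}+\varepsilon^2).\tag{37}$$

The capillary term appears on the right of (37) and on the left of (31), so it telescopes. Put

$$Z_m=\tfrac12\|e^m\|_m^2+\sigma\mathcal E_m+\sigma\tau\mathcal E_m'[e^m_-],$$

and add $\sigma$ times (37) to (31) at level $m$. Fix $\lambda$ small, and then take $c_0$ small. We obtain

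$$Z_m+c_1\mathcal D_m+\tfrac\sigma{16}R_m^2\le Z_{m-1}+\tfrac{c_1}2\mathcal D_{m-1}+C\tau(A_m+A_{m-1}+\varepsilon^2).$$

By (18),

$$Z_m\ge\tfrac12\|e^m\|^2_m+\tfrac\sigma2\mathcal E_m-\tfrac{c_1}4\mathcal D_m .$$

Summing, and using $M_0\lesssim\varepsilon^2$, we find for every $m\le n$ that

$$\|e^m\|_m^2+\mathcal E_m+\sum_{i\le m}(\mathcal D_i+R_i^2)\lesssim\varepsilon^2+\tau\sum_{i\le m}A_i .$$

By (22), $G_m\lesssim\mathcal E_{m-1}+\mathcal D_{m-1}+\tau A_{m-1}+\varepsilon^2$, so $G_m$ obeys the same bound. Therefore

$$M_m\le C\varepsilon^2+C\tau\sum_{i\le m}M_i\qquad(m\le n).$$

The discrete Gronwall inequality gives $M_n\le C_*\varepsilon^2$, with $C_*$ independent of $n$, $h$, $\tau$ and $c_0$. Decrease $c_0$ so that $C_*c_0\le1$. Then (4) gives $M_n\le\kappa$, which closes the induction.

Thus $M_n\le C_*\varepsilon^2$ for all $t_n\le T$. By Lemma 5 and (8),

$$\|\hat u^n-u(t_n)\|_{H^1(D^n)}\lesssim h^k+\mathcal E_n^{1/2}\lesssim\varepsilon .$$

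The velocity, interface and level set estimates now follow from (6), (11) and the definition of $M_n$. The pressure estimate follows from $\tau^2\sum_n\|q^n\|^2_{D^n}\lesssim\varepsilon^2$ and interpolation. The inclusion $\Omega_\pm(t_n)\subset D^n_\pm$ follows from (5). ∎

## 8. Scope

The theorem needs no smallness of the data, of $T$, or of the coefficient jumps, although the constants depend on them. It assumes a smooth solution, so it does not cover topological changes. It also assumes exact integration. The $C^1$ continuity of the level set space is used in Lemma 7, and we make no claim for other reinitialisation procedures. We do not claim that the factor $\tau^{-1/2}$, condition (4), or the restriction $k\ge4$ in three dimensions is sharp.
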